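\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Rmk}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\G}{\Gamma}
\newcommand{\ba}{\backslash}
\newcommand{\fr}{\mathfrak}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}:}

\begin{document}

\title[Lattice orbits on homogeneous spaces]{Orbits of lattices on arbitrary homogeneous spaces of a semisimple group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
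Let $\G$ be a lattice in a connected semisimple Lie group $G$ with finite center. Gorodnik and Oh proved that dense $\G$-orbits in $G/Q$ are equidistributed, jointly with Cartan sectors, when $Q$ contains a maximal connected split solvable subgroup. They conjectured equidistribution for all cocompact $Q$. We determine the asymptotic distribution for every closed subgroup $Q$ and every orbit. In particular, the conjecture holds for every compact homogeneous space that does not map onto one of an explicit family of circle bundles over the Furstenberg boundary. On the remaining spaces the distribution is asymptotically periodic in the radius, and we compute it. Unless its mass escapes to infinity, every orbit has a manifold as its closure, and is equidistributed there after an average over the radius.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $\G$ be a lattice in $\SL_2(\R)$, and let $\G_T$ be the set of its elements that move the center of the hyperbolic disc by less than $T$. Up to finite covers, $\SL_2(\R)$ has three kinds of compact homogeneous spaces $Y$ of positive dimension. The sets $\G_Ty$ behave on them as follows.
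\begin{itemize}
\item[A.] On the circle at infinity, every orbit is equidistributed.
\item[B.] On a quotient by a cocompact lattice, every dense orbit is equidistributed.
\item[C.] On a torus $(\R^2-\{0\})/(v\sim\lambda v)$, $\lambda>1$, every orbit is dense, but its distribution rotates with $T$. For a unit vector $v$ and $s\in\R$,
$$
\frac1{\#\G_T}\sum_{\gamma\in\G_T}\|\gamma v\|^{2is}
=\frac{e^{isT}}{1+is}\int_0^{2\pi}|\cos\theta|^{2is}\,\frac{d\theta}{2\pi}+o(1).
$$
The integral is never zero, and $\|\cdot\|^{2is}$ is a function on the torus when $s\log\lambda\in\pi\Z$.
\end{itemize}
Statements (A) and (B) are instances of theorems of Gorodnik and Oh \cite{GO}, whose main result also makes the position of $\gamma y$ in (A) independent of the Cartan sector containing $\gamma$. Statement (C) is an instance of Theorem \ref{main} below.

Our aim is to extend the main result of \cite{GO} to all homogeneous spaces of all semisimple groups. For dense orbits in compact spaces, the mechanism behind (C) turns out to be the only obstruction. We work with the following data:
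\begin{itemize}
\item $G$ -- a connected noncompact semisimple Lie group with finite center, possibly with compact factors;
\item $G=KAN=KA^+K$ -- Iwasawa and Cartan decompositions, with $M$ the centralizer of $A$ in $K$, $P=MAN$ and $r=\dim A$;
\item $d$ -- an invariant Riemannian metric on $K\ba G$;
\item $\G$ -- any lattice in $G$, and $g$ -- any element of $G$;
\item $Q$ -- any closed subgroup of $G$, with $Y=G/Q$ and $y=eQ$.
\end{itemize}
Since $Q$ is arbitrary, so is the point $y$. Put $|h|=d(K,Kh)$, $G_T=\{h:|h|<T\}$ and $A^+_T=A^+\cap G_T$. Let $2\rho$ be the sum of the positive roots with multiplicities, and $\delta$ its norm. Throughout, $\Omega_1\subset K$ is a Borel set with $M\Omega_1=\Omega_1$ and with boundary of measure zero, and $|\Omega_1|$ is its measure for the Haar probability $dk$. For $\Omega_2\subset Y$ we compare
$$
\cN_T(\Omega_1,\Omega_2)=\#\{\gamma\in\G\cap g^{-1}KA_T^+\Omega_1:\ \gamma y\in\Omega_2\}
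$$
with $V_T=\Vol(G_T)/\Vol(G/\G)$.

We say that $Y$ is \emph{of finite type} if there is a parabolic subgroup $R$ (possibly $G$), with unipotent radical $U$, such that $U\subset Q\subset R$ and $F=R/Q$ has an $R$-invariant probability measure $m_F$. We then fix such an $R$ and put
$$
\nu=\int_K k\,m_F\,dk .
$$
This probability measure on $Y$ has a smooth positive density, and it is unchanged if we move the base point and conjugate $R$ accordingly. All compact homogeneous spaces are of finite type. This is essentially due to Witte \cite{Wi}, and it also follows from part (1) of the theorem below.

For $\tau>0$ let
$$
P_\tau=\{man\in P:\ 2\rho(\log a)\in\tau\Z\},
$$
so that $G/P_\tau$ is a circle bundle over the Furstenberg boundary $G/P$. A space of finite type is \emph{resonant} if it maps equivariantly onto some $G/P_\tau$. In that case we take the largest such $\tau$. We also arrange that $Q\subset P$ by conjugating $A^+$ in $K$, which only relabels the sectors. Then $Y=KAy$, and we define
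\begin{align*}
\vartheta(kay)&=2\rho(\log a)\in\R/\tau\Z,\\
b(k)&=-2\rho(\log a)\quad\text{for }k\in K\cap\bar NMaN,\\
\Phi(x)&=c\sum_{j\in\Z,\ x+j\tau>0}(x+j\tau)^{(r-1)/2}e^{-(x+j\tau)}.
\end{align*}
Here $\bar N$ is opposite to $N$, and $c$ is chosen so that $\Phi$ has mean one on $\R/\tau\Z$.

\begin{Thm}\label{main}
{\rm(1)} If $Y$ is not of finite type, then $\cN_T(K,\Omega_2)=o(V_T)$ for every compact $\Omega_2\subset Y$.

Now let $Y$ be of finite type, let $\G y$ be dense, and let $\Omega_2\subset Y$ be a Borel set with boundary of measure zero.

{\rm(2)} If $Y$ is not resonant, then
$$
\lim_{T\to\infty}\frac{\cN_T(\Omega_1,\Omega_2)}{V_T}=|\Omega_1|\,\nu(g\Omega_2).
$$

{\rm(3)} If $Y$ is resonant, then as $T\to\infty$,
$$
\frac{\cN_T(\Omega_1,\Omega_2)}{V_T}
=\int_{\Omega_1}\int_{g\Omega_2}\Phi\big(\delta T-b(k)-\vartheta(x)\big)\,d\nu(x)\,dk+o(1).
$$
\end{Thm}

When $Q$ contains a conjugate of $AN$, part (2) is \cite[Theorem 1.2]{GO}. When $Q$ is a lattice, it is \cite[Theorem 1.9]{GO} with sectors added. The assumption of density can also be removed.

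\begin{Thm}\label{all}
Let $Y$ be of finite type. Then $\overline{\G y}$ is a submanifold of $Y$. It carries a probability measure $\nu_{y,g}$ with smooth positive density such that
\begin{equation}\label{ces}
\lim_{T\to\infty}\frac1T\int_1^T\frac{\cN_t(\Omega_1,\Omega_2)}{V_t}\,dt=|\Omega_1|\,\nu_{y,g}(\Omega_2)
\end{equation}
for every Borel set $\Omega_2\subset Y$ with $\nu_{y,g}(\partial\Omega_2)=0$. For a dense orbit, $\nu_{y,g}=g^{-1}\nu$.

The ratio $\cN_T(\Omega_1,\Omega_2)/V_T$ itself converges if $Q$ is not amenable, or if $G$ has no compact factors and $Y$ is not resonant.
\end{Thm}

These statements leave convergence undecided only for non-dense orbits with $Q$ amenable, which occur only when $G$ has compact factors. Theorem \ref{minimal} gives the asymptotics, and a necessary and sufficient condition for convergence, in that case too.

\subsection{Lattice actions on compact homogeneous spaces}
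Conjecture 1.8 of \cite{GO} predicts that on any compact homogeneous space $Y$, all dense $\G$-orbits are equidistributed with respect to one smooth measure. Theorem \ref{main} decides it for each $Y$. Write $D_x$ for the Dirac mass at $x$, and $\mathbf c$ for the Harish-Chandra function, normalized by $\mathbf c(\rho)=1$.

\begin{Cor}\label{conj}
Let $Y$ be compact and $\G y$ dense. The measures $V_T^{-1}\sum_{\gamma\in\G\cap G_T}D_{\gamma y}$ converge if and only if $Y$ is not resonant, and then the limit is $\nu$.

If $Y$ is resonant, their limit points are the measures $\Theta(x-\vartheta)\,\nu$, $x\in\R/\tau\Z$, where
$$
\Theta(x)=\sum_{s\in(2\pi/\tau)\Z}w(s)e^{isx},\qquad
w(s)=\frac{\mathbf c((1+2is)\rho)}{(1+is)^{(r+1)/2}}.
$$
These measures are pairwise distinct, and none has a $C^\infty$ density.
\end{Cor}

The criterion depends neither on $\G$ nor on the metric. It shows that the conjecture is true whenever $Q$ is not amenable, and whenever $Q/Q^\circ$ does not map onto $\Z$. For $Q=M\exp(\Lambda)N$, with $\Lambda$ a lattice in $\fr a=\log A$, dense orbits are equidistributed exactly when $\rho(\Lambda)$ is dense in $\R$. This is the generic situation in higher rank, and it never occurs in rank one.

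Besides \cite{GO}, the closest earlier results are the following. Gorodnik and Maucourant \cite{GM} gave another proof for parabolic $Q$. The case of a lattice $Q$ was also treated by Oh \cite{Oh} and by Gorodnik and Weiss \cite{GW}. Bersudsky and Xing \cite{BX1,BX2} found the distribution of dense orbits, ordered by norm balls, in spaces of rank $m$ discrete subgroups of $\R^{m+1}$. There the stabilizer has positive dimension and infinitely many components; see also \cite{BS}.

For spaces that are not of finite type, we prove only that the mass escapes. Finer asymptotics, with a smaller normalization, are obtained for many connected or algebraic $Q$ in \cite{GW,GN}, and with error terms in \cite{LS}.

\subsection{The rate of convergence}
The error term in Theorem \ref{main}(2) cannot be improved in general, even for smooth test functions.

\begin{Prop}\label{rate}
Suppose that $G$ has no compact factors and $r\ge2$. Let $\e(T)>0$ decrease to zero. Then there are a compact nonresonant space $Y$, in which every $\G$-orbit is dense, and $f\in C^\infty(Y)$ such that
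$$
\limsup_{T\to\infty}\frac1{\e(T)}\Big|\frac1{V_T}\sum_{\gamma\in\G\cap G_T}f(\gamma y)-\nu(f)\Big|=\infty .
$$
\end{Prop}

\subsection{Patterson--Sullivan sums}
With the weights of the Poincar\'e series in place of balls, there are no exceptional spaces.

\begin{Cor}\label{ps}
If $Y$ is of finite type, in particular if it is compact, then
$$
\lim_{s\to\delta^+}\frac{\sum_{\gamma\in\G}e^{-s|g\gamma|}D_{\gamma y}}{\sum_{\gamma\in\G}e^{-s|g\gamma|}}=\nu_{y,g}.
$$
\end{Cor}

\section{Main ingredients of the proofs}

As in \cite{EM,GO}, we replace sums over $\G$ by integrals over $G$, here along an orbit in $G/\G\times Y$. For $Y$ of finite type, large spheres in this orbit are equidistributed up to the action of a compact torus of automorphisms of $Y$. The position in this torus is governed by the Cartan projection. In a ball of radius $T$, the Cartan projection is spread over a distance $\sqrt T$ along $\ker\rho$, but only over a bounded distance transversally. Hence the only characters of the torus that survive are those proportional to $\rho$.

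\subsection{Counting and the strong wavefront lemma}
For $h=k_1ak_2\in KA^+K$ put $\kappa(h)=Mk_2\in M\ba K$. This is well defined if $a$ is regular, and otherwise we make any choice. Let $\mathcal C$ be the set of $a\in A$ with $\alpha(\log a)\ge1$ for all positive roots $\alpha$. We say that $a\to\infty$ \emph{regularly} if $\alpha(\log a)\to+\infty$ for all positive $\alpha$.

\begin{Thm}[{\cite{EM}, \cite[Theorems 1.6 and 2.1]{GO}}]\label{wave}
We have $\#\{\gamma\in\G:|g\gamma|<T\}\sim V_T$. The distance between $\kappa(oh)$ and $\kappa(h)$ tends to zero as $o\to e$, uniformly in $h\in K\mathcal CK$.
\end{Thm}

\subsection{Expanding translates}
We use two standard facts.
\begin{itemize}
\item[(F1)] If $\Lambda\subset L'\subset L$ are closed subgroups and $L/\Lambda$ has a finite invariant measure, then so do $L/L'$ and $L'/\Lambda$ \cite[Lemma 1.6]{Rag}.
\item[(F2)] In a unitary representation of a connected simple Lie group with finite center, a vector fixed by a noncompact closed subgroup is invariant \cite{HM}.
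\end{itemize}

\begin{Thm}[Ratner, Shah]\label{shah}
Let $Z$ be a homogeneous space of a Lie group $L$ with an invariant probability measure. Let $S=K_SA_SN_S$ be a connected semisimple group with finite center and no compact factors, acting through a homomorphism $S\to L$. Let $z\in Z$.

Then $\overline{Sz}=Ez$ for a closed connected subgroup $E\subset L$ containing the image of $S$, and $Ez$ has an $E$-invariant probability measure. For every absolutely continuous probability measure $\omega$ on $N_S$, the measures $\int D_{anz}\,d\omega(n)$ converge to it as $a\to\infty$ regularly in $A_S$.
\end{Thm}

If the stabilizer $\Lambda$ of $z$ is discrete, this is \cite{Ra} together with \cite[Theorem 1.4]{Sh}; compare \cite[Theorem 6.2]{GO}. The general case reduces to that one as follows. Send each point of $Z$ to the Lie algebra of its stabilizer. This gives an $S$-invariant probability measure on a Grassmannian, and such a measure is supported on fixed points \cite{F}. So $S$ maps into the normalizer $L'$ of $\Lambda^\circ$. The orbit $L'z$ is closed, and $\Lambda/\Lambda^\circ$ is a lattice in $L'/\Lambda^\circ$ by (F1).

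\subsection{Parabolic subgroups}\label{par}
We recall some structure theory \cite[Ch.~VII]{Kn}. Let $R\supset P$ be parabolic, with unipotent radical $U$. Let $A_R\subset A$ be the split center of its standard Levi subgroup, and $S$ the product of the noncompact simple factors of that Levi subgroup. Then $SA_RU$ is normal in $R$, and
$$
R=MSA_RU,\qquad A=(A\cap S)\times A_R,\qquad N=(N\cap S)U .
$$
The group $S$ is trivial only for $R=P$. Otherwise $\fr a\cap\fr s$ contains a simple coroot, so
\begin{equation}\label{rho}
\rho|_{\fr a\cap\fr s}\ne0\qquad\text{if }R\ne P .
\end{equation}

Almost every $k\in K$ has a Bruhat decomposition $k=\bar n\,m\,e^{\eta(k)}n(k)$ in $\bar NMAN$. Both $\eta(k)$ and $n(k)$ depend only on $Mk$, and $Mk\mapsto n(k)$ is a diffeomorphism from an open conull subset of $M\ba K$ onto $N$. We have $b=-2\rho\circ\eta$, and
\begin{equation}\label{bru}
ak=(a\bar na^{-1})\,m\,e^{\eta(k)}\,a\,n(k).
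\end{equation}
The first factor stays bounded for $a\in A^+$, and tends to $e$ as $a\to\infty$ regularly.

\begin{Lem}\label{amen}
Let $Y$ be of finite type. Then $Q$ is amenable if and only if $R$ is minimal. If $R=P$, the projection $A_Q$ of $Q$ to $A$ is closed and cocompact, $K\ba Y=A/A_Q$, and $\nu$ projects to the Haar measure of this torus.

The space $Y$ is resonant if and only if $R$ is minimal, say $R=P$, and $2\rho(\log A_Q)$ is discrete. This group is then $\tau\Z$.
\end{Lem}

\begin{proof}
Since $R/Q$ has a finite invariant measure, $Q$ is amenable if and only if $R$ is, that is, if and only if $R$ is minimal. Let $R=P$. Then $A_Q$ is closed because $N\subset Q$ and $M$ is compact. The Iwasawa decomposition gives $K\ba Y=M\ba P/Q=A/A_Q$. The image of $m_F$ is an $A$-invariant probability measure on this group, which is therefore compact.

If $Y$ is resonant, then $Q$ is amenable. Finally, $P$ is the only minimal parabolic subgroup containing $N$. So for $R=P$, the group $Q$ is conjugate into $P_\tau$ only if $Q\subset P_\tau$.
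\end{proof}

\section{Volume estimates}

Let $\beta_T$ be the probability measure on $\log A_T^+$ with density proportional to $\xi(H)=\prod_{\alpha>0}(2\sinh\alpha(H))^{m_\alpha}$, where $m_\alpha$ is the multiplicity of $\alpha$. Normalized Haar measure on $G_T$ is the image of $dk_1\,d\beta_T(H)\,dk_2$ under $k_1e^Hk_2$. For $\ell\in\fr a^*$ put $\hat\beta_T(\ell)=\int e^{i\ell(H)}d\beta_T(H)$. The next lemma refines \cite[Lemma 5.4]{GO}.

\begin{Lem}\label{vol}
As $T\to\infty$, the following hold.
\begin{enumerate}
\item $\Vol(G_T)\sim CT^{(r-1)/2}e^{\delta T}$ for some $C>0$.
\item In $\beta_T$-probability, $e^H\to\infty$ regularly, and $|\ell(H)|\to\infty$ for every nonzero $\ell\in\fr a^*$.
\item If $\ell\notin\R\rho$, then $\hat\beta_T(\ell)\to0$. For $s\in\R$,
$$
\hat\beta_T(2s\rho)=e^{is\delta T}(1+is)^{-(r+1)/2}+o(1).
$$
\end{enumerate}
\end{Lem}

\begin{proof}
Let $u$ be the unit vector with $2\rho(u)=\delta$. It lies in the interior of the chamber and is orthogonal to $\ker\rho$. Write
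$$
H=(T-x/\delta)u+\sqrt T\,v,\qquad x\in\R,\ v\in\ker\rho .
$$
Then $2\rho(H)=\delta T-x$, and $\|H\|<T$ means $\|v\|^2<2x/\delta-x^2/(\delta^2T)$. Consider $e^{-\delta T}\xi(H)$ on $\log A_T^+$, extended by zero, as a function of $(x,v)$. It is bounded by the integrable function
$$
p(x,v)=e^{-x}\,1_{\{\|v\|^2<2x/\delta\}}
$$
and converges to it pointwise, hence in $L^1$. This gives (1), and shows that the law of $(x,v)$ converges in total variation to a multiple of $p$.

In particular $H/T\to u$ in probability. If $\ell\ne0$ and $\ell(u)=0$, then $\ell(H)=\sqrt T\ell(v)$, and $\ell(v)\ne0$ almost everywhere. This proves (2).

If $\ell\notin\R\rho$, then $\ell$ is nonzero on $\ker\rho$, and $\hat\beta_T(\ell)\to0$ by the Riemann--Lebesgue lemma. The $x$-marginal of $p$ is proportional to $x^{(r-1)/2}e^{-x}$ on $x>0$, which gives the last formula.
\end{proof}

Let $\mu$ be the invariant probability measure on $G/\G$, and put $z=(e\G,y)$. The group $G$ acts diagonally on $G/\G\times Y$. For $\phi\in C(M\ba K)$, $f\in C_c(Y)$ and $\Psi\in C_c(G/\G\times Y)$ define
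\begin{align*}
\Sigma_T(\phi,f)&=\frac1{V_T}\sum_{|g\gamma|<T}\phi(\kappa(g\gamma))f(g\gamma y),\\
I_T(\phi,\Psi)&=\frac1{\Vol(G_T)}\int_{G_T}\phi(\kappa(h))\Psi(hz)\,dh .
\end{align*}
Choose $\chi_\e\in C_c(G)$, nonnegative and of integral one, with supports contained in $G_\e$ and shrinking to $e$. The functions
$$
\psi_\e(h\G)=\Vol(G/\G)\sum_{\gamma\in\G}\chi_\e(h(g\gamma)^{-1})
$$
are probability densities for $\mu$ that concentrate at $g\G$.

\begin{Lem}\label{comp}
{\rm(1)} We have
$$
\lim_{\e\to0}\limsup_{T\to\infty}|\Sigma_T(\phi,f)-I_T(\phi,\psi_\e\otimes f)|=0 .
$$
Only $o(V_T)$ of the elements $g\gamma\in G_T$ lie outside $K\mathcal CK$.

{\rm(2)} There are a compact set $\mathcal U\subset G$ and $C>0$ such that for every open or compact $B\subset Y$,
$$
\cN_T(K,B)\le C\Vol\{h\in G_{T+1}:\ hy\in\mathcal UgB\}.
$$
\end{Lem}

\begin{proof}
Take a compact neighborhood $\mathcal U\subset G_1$ of $e$ for which the sets $\mathcal Ug\gamma$ are disjoint. Comparing volumes gives (2). Multiplication by $\mathcal U$ moves Cartan projections by a bounded amount. So the same comparison, with Lemma \ref{vol}(1) and (2), gives the second assertion of (1). Next,
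$$
I_T(\phi,\psi_\e\otimes f)=\frac1{V_T}\sum_\gamma\int\chi_\e(o)1_{G_T}(og\gamma)\phi(\kappa(og\gamma))f(og\gamma y)\,do .
$$
The factor $1_{G_T}(og\gamma)$ differs from $1_{G_T}(g\gamma)$ only if $|g\gamma|$ is within $\e$ of $T$. By Theorem \ref{wave} and Lemma \ref{vol}(1), this happens for $(O(\e)+o(1))V_T$ elements. For $g\gamma\in K\mathcal CK$, deleting $o$ changes the other two factors by a uniformly small amount, by Theorem \ref{wave} and the uniform continuity of $f$.
\end{proof}

\section{Escape of mass}

\begin{proof}[\bf Proof of Theorem \ref{main}(1)]
Suppose that $Y$ is not of finite type. By Lemma \ref{comp}(2), it suffices to show that for every $K$-invariant compact set $B\subset Y$,
\begin{equation}\label{esc}
\int\big|\{k\in K:\ e^Hky\in B\}\big|\,d\beta_T(H)\to0 .
\end{equation}
Let $J\supset Q$ be the normalizer of the Lie algebra $\fr q$ of $Q$.

\step1 We claim that \eqref{esc} holds if $J$ contains no conjugate of $AN$.

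Let $v\in V=\bigwedge^{\dim Q}\fr g$ represent $\fr q$, so that $J$ is the stabilizer of $[v]\in\mathbb P(V)$. Let $\mathcal X\subset\mathbb P(V)$ be the compact set of $AN$-fixed points. The image of $B$ under $hy\mapsto h[v]$ is compact and disjoint from $\mathcal X$.

Write $V=\bigoplus V_\chi$, where $V_\chi$ is the sum of the irreducible submodules with highest restricted weight $\chi$. Let $\pi_\chi$ be the projection of $V_\chi$ onto its $\chi$-weight space. The lines in this weight space belong to $\mathcal X$. The kernel of $\pi_\chi$ is $\bar NA$-invariant and contains no nonzero submodule. Since $G=\bar NAK$, for each nonzero component $v_\chi$ the analytic function $k\mapsto\pi_\chi(kv_\chi)$ is not identically zero. It is therefore nonzero almost everywhere. As $e^H\to\infty$ regularly,
$$
e^Hkv=\sum_{v_\chi\ne0}e^{\chi(H)}\big(\pi_\chi(kv_\chi)+o(1)\big).
$$
By Lemma \ref{vol}(2), applied to the differences of the weights, a single term dominates with probability tending to one. So the distance from $e^Hk[v]$ to $\mathcal X$ tends to zero in probability. This proves the claim.

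From now on we may assume that $AN\subset J$, after conjugating $AN$ in $K$.

\step2 We claim that $SA_RU\subset J\subset R$ for some parabolic $R\supset P$.

This is known (see \cite{Wi}), and we recall the proof. The algebra $\fr j$ is the sum of its $\fr a$-weight spaces. Suppose that it meets $\fr g_{-\alpha}$ nontrivially, where $\alpha>0$. Then it contains a copy of $\fr{sl}_2$ whose Weyl element maps $\fr g_\alpha$ onto $\fr g_{-\alpha}$, and so it contains $\fr g_{-\alpha}$. Hence $\fr j+\fr m$ is a parabolic subalgebra $\fr r$, and $\fr j\supset\fr s+\fr a+\fr u$. The radical of the Killing form restricted to $\fr j$ is $\fr u$. So $J$ normalizes $\fr u$, which gives $J\subset R$.

\medskip
The closed subset $Jy$ of $Y$ is the quotient of $J/Q^\circ$ by a discrete subgroup. Right Haar measure induces a Radon measure $\sigma$ on it, with
\begin{equation}\label{mod}
\sigma(jB')=\big|\det\Ad(j)|_{\fr j/\fr q}\big|\,\sigma(B'),\qquad j\in J .
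\end{equation}

\step3 We claim that for every $\e>0$ there are $C>0$ and a compact set $B'\subset Jy$ such that
$$
|\{k:\ aky\in B\}|\le\e+C\sigma(B'\cap a^{-1}B')\qquad\text{for all }a\in A^+ .
$$

Take a compact set $\Omega\subset K\cap\bar NMAN$ with $|\Omega|>1-\e$, and a compact neighborhood $\mathcal D$ of $e$ in $J\cap MA\bar N$. The sets $a\mathcal Da^{-1}$, $a\in A^+$, are uniformly bounded. By \eqref{bru}, there is a compact set $B'\subset Jy$, containing $\mathcal Dn(\Omega)y$, such that
$$
k\in\Omega,\ aky\in B\quad\Longrightarrow\quad a\mathcal Dn(k)y\subset B'.
$$
The product map $(J\cap MA\bar N)\times N\to J$ is an open embedding. So $(q,k)\mapsto qn(k)y$ is a submersion, and it sends Haar measure on $\mathcal D\times\Omega$ to a measure with bounded density with respect to $\sigma$. The claim follows.

\step4 We claim that $\int\sigma(B'\cap e^{-H}B')\,d\beta_T(H)\to0$. This will finish the proof.

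The algebra $\fr j/(\fr q+\fr u)$ is reductive, hence unimodular. Therefore the factor in \eqref{mod} for $j=e^H$ is the determinant of $e^H$ on $\fr u/(\fr u\cap\fr q)$. If $U\not\subset Q$, it tends to infinity as $e^H\to\infty$ regularly. Then $\sigma(e^{-H}B')\to0$, and the claim follows.

Let $U\subset Q$ and $R=P$. If the closed subgroup $A_Q$ were cocompact in $A$, the compact space $P/Q$ would have a $P$-invariant probability measure by amenability, and $Y$ would be of finite type. So some nonzero $\ell\in\fr a^*$ vanishes on $\log A_Q$. The function $many\mapsto\ell(\log a)$ is well defined and continuous on $Py$. Thus $B'\cap e^{-H}B'$ is empty when $|\ell(H)|$ is large, and we apply Lemma \ref{vol}(2).

Finally, let $U\subset Q$ and $R\ne P$. Then $SA_RU$ acts unitarily on $L^2(\sigma)$, with $U$ acting trivially. It has no invariant vector $f\ne0$, since otherwise the $M$-average of $|f|^2\sigma$ would be a finite $R$-invariant measure on $R/Q$. Write $1_{B'}=f_0+f_1$, where $f_0$ is $S$-invariant and $f_1$ is orthogonal to the $S$-invariant vectors. Then
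$$
\sigma(B'\cap a^{-1}B')=\langle af_0,f_0\rangle+\langle af_1,f_1\rangle .
$$
As $a\to\infty$ regularly, any weak limit of $af_1$ is $N$-invariant, because $a^{-1}na\to e$. By (F2) it is $S$-invariant, hence zero. The spectral measure of $f_0$ for $A$ is carried by the forms vanishing on $\fr a\cap\fr s$, and it has no atom at $0$. By \eqref{rho} it gives no mass to $\R\rho$. Lemma \ref{vol}(3) and dominated convergence now give $\int\langle e^Hf_0,f_0\rangle\,d\beta_T(H)\to0$.
\end{proof}

\section{Equidistribution of translates in $G/\G\times Y$}\label{trans}

In Sections \ref{trans}--\ref{dist} the space $Y$ is of finite type. After conjugating $A^+$ in $K$ we have $R\supset P$, and we use the notation of \S\ref{par}.

The group $A_R$ is central in $R/U$, so it normalizes $Q$. The Lie group $N_R(Q)/Q$ has finite Haar measure by (F1), so it is compact. Hence the closure of the image of $A_R$ in it is a compact torus $\TT$. This torus acts on $Y$ by right multiplication, commuting with $G$, and we let it act on products through the factor $Y$. Let
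$$
\mathbf t:A=(A\cap S)\times A_R\to\TT
$$
be the natural homomorphism, trivial on $A\cap S$. It has dense image. An element $a\in A_R$ acts on $F=Ry$ as $\mathbf t(a)$, and $U$ acts trivially on $F$.

Let $G'$ be the product of the simple factors of $G$ that are not contained in $R$. It contains $A_RU$, and each of its simple factors meets $U$ in a noncompact subgroup. Put
$$
\G'=\overline{G'\G},\qquad Z=G/\G\times F,\qquad\bar Z=G/\G'\times F .
$$
Then $\bar Z$ is a homogeneous space of finite volume of $L=G/G'\times R/U$. In the diagonal action of $R$ on $\bar Z$, the group $U$ acts trivially and $A_R$ acts through $\mathbf t$.

The fibers of $Z\to\bar Z$ are translates of $\G'/\G$, and they carry invariant probability measures by (F1). Integrating these defines the \emph{lift} to $Z$ of any measure on $\bar Z$. Let $\bar z\in\bar Z$ be the image of $z$. Let $\bar\mu_z$ be the measure on $\overline{S\bar z}$ given by Theorem \ref{shah}, and let $\mu_z$ be its lift.

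\begin{Prop}\label{horo}
Let $\omega$ be an absolutely continuous probability measure on $N$. If $a_i\to\infty$ regularly and $\mathbf t(a_i)\to t$, then $\int D_{a_inz}\,d\omega(n)\to t\mu_z$.
\end{Prop}

\begin{proof}
Write $a^S$ and $n^S$ for the components in $A\cap S$ and $N\cap S$. Then $a_in\bar z=\mathbf t(a_i)a_i^Sn^S\bar z$. Here $a_i^S\to\infty$ regularly in $S$, and $n^S$ has an absolutely continuous law. By Theorem \ref{shah}, the projections of our measures to $\bar Z$ converge to $t\bar\mu_z$. Apply the same theorem to the product of all noncompact factors of $G$. It shows that the projections to $G/\G$ converge to a probability measure $\mu^*$, which is in particular $G'$-invariant.

So the sequence is tight. Let $\lambda$ be a limit point. It remains to show that $\lambda$ is the lift of its projection to $\bar Z$.

The measure $\lambda$ is $N$-invariant, because $a_i^{-1}na_i\to e$ and translation is continuous on $L^1(N)$. For a Borel set $B\subset F$, consider the measure $\lambda_B=\lambda(\,\cdot\times B)\le\mu^*$ on $G/\G$. It is $U$-invariant, since $U$ acts trivially on $F$. Its density is then a $U$-invariant vector in $L^2(\mu^*)$. By (F2), $\lambda_B$ is $G'$-invariant.

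The corresponding Radon measure on $G$ is left $G'$-invariant and right $\G$-invariant. As $G'$ is a unimodular almost direct factor of $G$, this measure is also right $G'$-invariant. It is therefore right $\G'$-invariant, which says that $\lambda_B$ is the lift of its projection to $G/\G'$. Since $B$ is arbitrary, the proposition follows.
\end{proof}

For $t\in\TT$ put $\lambda_t=\int_Kk\,t\mu_z\,dk$. This is a probability measure on $G/\G\times Y$ that depends continuously on $t$.

\begin{Thm}\label{balls}
As $T\to\infty$,
$$
I_T(\phi,\Psi)=\int_K\phi(k)\int\lambda_{\mathbf t(\exp(H+\eta(k)))}(\Psi)\,d\beta_T(H)\,dk+o(1).
$$
\end{Thm}

\begin{proof}
Both sides are unchanged if $\Psi$ is averaged over $K$, so let $\Psi$ be $K$-invariant. By Lemma \ref{vol}(2) and the compactness of $\TT$, it suffices to show that
\begin{equation}\label{sph}
\int_K\phi(k)\Psi(a_ikz)\,dk\to\int_K\phi(k)\,\big(t\,\mathbf t(e^{\eta(k)})\mu_z\big)(\Psi)\,dk
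\end{equation}
whenever $a_i\to\infty$ regularly and $\mathbf t(a_i)\to t$.

By \eqref{bru} and the uniform continuity of $\Psi$, we may replace $\Psi(a_ikz)$ by $\Psi(e^{\eta(k)}a_in(k)z)$. Outside a set of small measure, divide $K$ into finitely many sets of positive measure on each of which $\phi$ and $\eta$ are close to constants $\phi_j$ and $\eta_j$. Replacing $\phi$ and $\eta$ by these constants changes both sides of \eqref{sph} by a small amount, uniformly in $i$. On the $j$th set $n(k)$ has an absolutely continuous law, and we apply Proposition \ref{horo} to the sequence $e^{\eta_j}a_i$.
\end{proof}

Put $\lambda=\int_\TT\lambda_t\,dt$, where $dt$ is the Haar probability measure.

\begin{Cor}\label{mean}
We have $I_T(\phi,\Psi)\to\lambda(\Psi)\int\phi\,dk$ in the Ces\`aro sense. If $R\ne P$, this holds in the ordinary sense.
\end{Cor}

\begin{proof}
A nontrivial character of $\TT$ pulls back to $e^{i\ell}$, where $\ell\in\fr a^*$ is nonzero and vanishes on $\fr a\cap\fr s$. By Lemma \ref{vol}(3), $\hat\beta_T(\ell)\to0$ in the Ces\`aro sense. If $R\ne P$, then $\ell\notin\R\rho$ by \eqref{rho}, so $\hat\beta_T(\ell)\to0$. Thus the image of $\beta_T$ in $\TT$ tends to Haar measure in the stated sense, and we apply Theorem \ref{balls}.
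\end{proof}

\section{Orbit closures}

\begin{Prop}\label{clos}
The set $\overline{Gz}$ is a submanifold of $G/\G\times Y$, and $\lambda$ has a smooth positive density on it. If $\G y$ is dense, then $\lambda=\mu\times\nu$. If $G'=G$, then $\G y$ is dense.
\end{Prop}

\begin{proof}
Write $\overline{S\bar z}=E\bar z$ as in Theorem \ref{shah}. The Lie algebra of $L$ is reductive. Let $\fr l_1$ be the sum of its noncompact simple ideals, and let $E_1$ be the connected subgroup with Lie algebra $\fr e\cap\fr l_1$. It is normal in $E$ and contains the image of $S$. Hence all its orbits in $E\bar z$ are dense.

\step1 We claim that $M$, mapped diagonally to $L$, normalizes $E_1$.

We have $\fr s=\fr g_1\oplus\fr s_2$, where $\fr g_1$ is the sum of the noncompact simple ideals of $\fr g$ contained in $\fr r$, and $\fr s_2=\fr s\cap\fr g'$. Then $\fr l_1=\fr g_1\oplus\fr g_1\oplus\fr s_2$. The image of $\fr s$ is the sum of the diagonal of $\fr g_1\oplus\fr g_1$ and $\fr s_2$. So $\fr e\cap\fr l_1$ is the sum of $\fr s_2$ and a subalgebra of $\fr g_1\oplus\fr g_1$ containing the diagonal. An element of $M$ preserves $\fr s_2$. Since $G$ is connected, it acts on both copies of $\fr g_1$ by the same inner automorphism. This proves the claim.

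\step2 Let $C=M\times\TT$. We claim that $\bar W=CE\bar z$ is a closed submanifold of $\bar Z$, on which $\bar\mu=\int_Cc\bar\mu_z\,dc$ has a smooth positive density.

By Step 1, each set $cE\bar z$ is a minimal closed $E_1$-invariant set. So any two of them are equal or disjoint. If $C_0$ is the stabilizer of $E\bar z$ in $C$, the smooth proper map
$$
C\times_{C_0}E\bar z\to\bar Z
$$
is therefore injective. It is equivariant for the group $C\ltimes E_1$, all of whose orbits in the source are dense. The set where its rank is maximal is open and invariant, so the rank is constant. An injective map of constant rank is an immersion. Hence the map is a closed embedding, and the claim follows.

\step3 We conclude the proof.

The set $\bar W$ is invariant under $R=MSA_RU$, and so is its preimage $W$ in $Z$. Since $G/\G\times Y=G\times_RZ$ and $G=KR$, the set $KW=G\times_RW$ is a closed $G$-invariant submanifold containing $z$. The map $K\times W\to KW$ is a proper surjective submersion. It sends the product of $dk$ and the lift of $\bar\mu$ to $\lambda$. So $\lambda$ has a smooth positive density on $KW$. By Corollary \ref{mean}, $\lambda$ is supported in $\overline{Gz}$. Thus $KW=\overline{Gz}$.

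The fiber of $\overline{Gz}$ over $h\G$ is $h\overline{\G y}$. Hence $\G y$ is dense if and only if $\bar W=\bar Z$. This is the case if $G'=G$, because $R$ is then transitive on $\bar Z=F$. When $\bar W=\bar Z$, the density of $\bar\mu$ with respect to the $L$-invariant measure is continuous and $C\ltimes E_1$-invariant, hence constant. The lift of $\bar\mu$ is then $\mu\times m_F$, and $\lambda=\mu\times\nu$.
\end{proof}

\section{Distribution of lattice points in sectors and in $Y$}\label{dist}

We regard $\Sigma_T$ as a measure on $M\ba K\times Y$. Its mass tends to one. By Lemma \ref{comp}(1),
\begin{equation}\label{count}
\cN_T(\Omega_1,\Omega_2)/V_T=\Sigma_T(\Omega_1\times g\Omega_2)+o(1).
\end{equation}
The family $\{\lambda_t\}$ is tight, so Theorem \ref{balls} and Lemma \ref{comp}(2) show that no mass of $\Sigma_T$ escapes as $T\to\infty$. It is therefore enough to study $\Sigma_T(\phi,f)$ for $\phi\in C(M\ba K)$ and $f\in C_c(Y)$.

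We first treat the case $R=P$, with no assumption on the orbit. Here $Y$ is compact, and $G'$ is the product of all noncompact factors. Put $K'=K\cap\G'$, so that $G/\G'=K/K'$. The $K'$-orbits in $K'\TT y$ form the torus
$$
\TT_y=\TT/\{t\in\TT:\ ty\in K'y\}.
$$
Call $s\in\R$ a \emph{frequency} of $y$ if $a\mapsto e^{2is\rho(\log a)}$ is the pullback of a character of $\TT_y$. For $h\in G$, let $f_h(t)$ be the mean of $f(kty)$ as $k$ runs over $K\cap h\G'$, which is a coset of $K'$. Then $f_h$ is a continuous function on $\TT_y$.

\begin{Thm}\label{minimal}
Let $R=P$. Then
\begin{equation}\label{form}
\Sigma_T(\phi,f)=\int_K\phi(k)\int f_g\big(\mathbf t(e^{H+\eta(k)})\big)\,d\beta_T(H)\,dk+o(1).
\end{equation}
If $f_g$ is a character with pullback $e^{i\ell}$, then
\begin{equation}\label{char}
\Sigma_T(\phi,f)=o(1)+
\begin{cases}
0,&\ell\notin\R\rho,\\[2pt]
\dfrac{e^{is\delta T}}{(1+is)^{(r+1)/2}}\displaystyle\int_K\phi\,e^{-isb}\,dk,&\ell=2s\rho .
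\end{cases}
\end{equation}
If $0$ is the only frequency of $y$, the measures $\Sigma_T$ converge. Otherwise even their projections to $Y$ do not converge.
\end{Thm}

\begin{proof}
Since $S$ is trivial, $\mu_z=\mu'\times D_y$, where $\mu'$ is the invariant probability measure on $\G'/\G$. The measure $\mu'$ is $K'$-invariant, and $\int_Kk\mu'\,dk=\mu$. Hence
$$
\lambda_t(\psi_\e\otimes f)=\int_{G/\G}\psi_\e(h\G)f_h(t)\,d\mu(h\G).
$$
As $f_h(t)$ is jointly continuous, this tends to $f_g(t)$ as $\e\to0$, uniformly in $t$. Lemma \ref{comp}(1) and Theorem \ref{balls} give \eqref{form}. Lemma \ref{vol}(3) then gives \eqref{char}.

If $0$ is the only frequency, the image of $\beta_T$ in $\TT_y$ tends to Haar measure, and \eqref{form} converges.

For the converse, let $\mathsf H(\bar n)$ be defined by $\bar n\in Ke^{\mathsf H(\bar n)}N$, and let $\theta$ be the Cartan involution. The element $\bar n=\theta(n(k))^{-1}$ lies in $k^{-1}Me^{-\eta(k)}N$. So $\mathsf H(\bar n)=-\eta(k)$, and $dk$ corresponds to the measure $e^{-2\rho(\mathsf H(\bar n))}d\bar n$. Therefore
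$$
\int_Ke^{-isb(k)}dk=\int_{\bar N}e^{-(2+2is)\rho(\mathsf H(\bar n))}d\bar n=\mathbf c((1+2is)\rho).
$$
By the Gindikin--Karpelevich formula \cite[Ch.~IV, \S6]{He}, $\mathbf c(\zeta)$ is a constant times the product, over the indivisible positive roots $\alpha$, of
$$
\frac{2^{-\zeta_\alpha}\,\mathbf\Gamma(\zeta_\alpha)}
{\mathbf\Gamma\big(\frac{m_\alpha}4+\frac{1+\zeta_\alpha}2\big)\,\mathbf\Gamma\big(\frac{m_\alpha}4+\frac{m_{2\alpha}+\zeta_\alpha}2\big)},
\qquad\zeta_\alpha=\frac{\langle\zeta,\alpha\rangle}{\langle\alpha,\alpha\rangle},
$$
where $\mathbf\Gamma$ is Euler's function. These factors are nonzero when $\operatorname{Re}\zeta_\alpha>0$. With Stirling's formula we obtain, for the function $w$ of Corollary \ref{conj},
\begin{equation}\label{w}
|w(s)|\asymp(1+|s|)^{-(r+1+\dim N)/2},\qquad s\in\R .
\end{equation}
Every continuous function on $\TT_y$ is of the form $f_g$, by the Tietze extension theorem. So a frequency $s\ne0$ gives an $f$ with $\Sigma_T(1,f)=w(s)e^{is\delta T}+o(1)$, and this has no limit.
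\end{proof}

The next lemma removes the dependence on $\G$ for dense orbits. Its proof is the classical argument, due to Onishchik, that central tori play no role in factorizations of compact semisimple groups.

\begin{Lem}\label{dense}
If $R=P$ and $\G y$ is dense, then $K'y=Ky$. Consequently $\TT_y=K\ba Y=A/A_Q$ and $f_g(t)=\int_Kf(kty)\,dk$.
\end{Lem}

\begin{proof}
In the compact semisimple group $G/G'$, let $D$ be the closure of the image of $Q$, and let $D_0$ be the image of $Q\cap M$. Since $[Q,Q]\subset(Q\cap M)N$, the closed subgroup $D_0$ is normal in $D$, with abelian quotient.

By density, $D$ is transitive on the connected manifold $G/\G'$. So the space of $D_0$-orbits in $G/\G'$ is a torus, over which $G/\G'$ is a fiber bundle with compact fibers. But $G/\G'$ has finite fundamental group, being homogeneous under $G/G'$. Hence the torus is a point. This means that $G=\G'(Q\cap M)$, so $K=K'(Q\cap M)$ and $K'y=Ky$.

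Since $\TT$ commutes with $K$, the group $K'$ is transitive on each orbit $Kty$. The remaining assertions follow from this and Lemma \ref{amen}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{all}]
The equivariant map $\overline{Gz}\to G/\G$ is a smooth fiber bundle, by Proposition \ref{clos}. So its fiber $\overline{\G y}$ is a submanifold. In the local coordinates $(h,x)\mapsto(h\G,hx)$, $x\in\overline{\G y}$, the measure $\lambda$ has the form $d\nu_{y,h}(x)\,d\mu(h\G)$. The measures $\nu_{y,h}$ have positive densities that are smooth in $(h,x)$. Hence
$$
\lim_{\e\to0}\lambda(\psi_\e\otimes f)=\int f(gx)\,d\nu_{y,g}(x).
$$
By Lemma \ref{comp}(1) and Corollary \ref{mean}, $\Sigma_T\to dk\times g\nu_{y,g}$ in the Ces\`aro sense, and in the ordinary sense if $R\ne P$. Since no mass escapes, $\nu_{y,g}$ is a probability measure. In view of \eqref{count} and Lemma \ref{amen}, this proves \eqref{ces} and the assertion for nonamenable $Q$. For a dense orbit, $\lambda=\mu\times\nu$ gives $g\nu_{y,g}=\nu$.

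Now let $R=P$, let $\G y$ be dense, and let $Y$ be nonresonant. By Lemma \ref{dense}, the frequencies of $y$ are the numbers $s$ with $2s\rho(\log A_Q)\subset2\pi\Z$. By Lemma \ref{amen}, only $s=0$ has this property. So $\Sigma_T$ converges by Theorem \ref{minimal}. If $G$ has no compact factors and $R=P$, then $G'=G$, and density is automatic by Proposition \ref{clos}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}(2) and (3)]
In the preceding proof we showed that $\Sigma_T\to dk\times\nu$ for every dense orbit in a nonresonant space. This is (2).

Let $Y$ be resonant. For $x\in\R/\tau\Z$, let $\Pi_x$ be the measure on $M\ba K\times Y$ with density $\Phi(x-b-\vartheta)$ with respect to $dk\times\nu$. The Fourier coefficient of $\Phi$ at $s\in(2\pi/\tau)\Z$ is $(1+is)^{-(r+1)/2}$. The characters of $A/A_Q$ with $\ell\in\R\rho$ are the functions $e^{is\vartheta}$ for these $s$. All other characters are nontrivial on the kernel of $\vartheta$. So for every character $f$ of $A/A_Q$, the value $\Pi_{\delta T}(\phi\otimes f)$ is the main term in \eqref{char}.

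Both $\Pi_{\delta T}$ and, by Lemma \ref{dense}, the main term of \eqref{form} depend only on the $K$-average of $f$. Approximating that average uniformly by linear combinations of characters, we get $\Sigma_T-\Pi_{\delta T}\to0$ weakly. The measures $\Pi_x$ are absolutely continuous and depend continuously on $x$ in total variation. Passing to subsequences along which $\delta T$ converges modulo $\tau$, we may therefore evaluate on $\Omega_1\times g\Omega_2$. Now \eqref{count} gives (3).
\end{proof}

\section{Compact spaces and the rate of convergence}

In this section $g=e$.

\begin{proof}[\bf Proof of Corollary \ref{conj}]
Since $\cN_T(K,Y)\sim V_T$, Theorem \ref{main}(1) shows that $Y$ is of finite type. The nonresonant case is Theorem \ref{main}(2). In the resonant case, the projection of $\Pi_x$ to $Y$ has density $\Theta(x-\vartheta)$, where $\Theta(x)=\int_K\Phi(x-b(k))\,dk$. The Fourier coefficients of this function are $w(s)$. By \eqref{w} they are summable and all nonzero, so the translates of $\Theta$ are distinct. They do not decay rapidly, so $\Theta$ is not $C^\infty$.
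\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{rate}]
For $\ell\in\fr a^*$ define $e_\ell(kan)=e^{i\ell(\log a)}$ on $G$, and put
$$
s_T(\ell)=V_T^{-1}\sum_{\gamma\in\G\cap G_T}e_\ell(\gamma).
$$
This is continuous in $\ell$. For an integer $q$, formula \eqref{char} for $G/P_{2\pi}$ gives $|s_T(2q\rho)|\to|w(q)|>0$.

Fix $\ell_0\notin\R\rho$, and for $x\in(0,1)$ put $\ell_{p,q}(x)=2q\rho+(qx-p)\ell_0$. Let $X_j$ be the set of $x$ for which
$$
|s_T(\ell_{p,q}(x))|>e^q\e(T)
$$
for some $T\ge j$ and some integers $q\ge j$ and $0\le p\le q$. It is open and contains every rational $x$. By Baire's theorem, some irrational $x$ lies in all $X_j$.

Let $Q$ consist of the elements $man\in P$ for which $\ell_0$ and $2\rho+x\ell_0$ both take values in $2\pi\Z$ at $\log a$. Then $Y=G/Q$ is compact. It is not resonant, since $2\rho(\log A_Q)=2\pi(\Z+x\Z)$. All orbits are dense by Proposition \ref{clos}. The functions $e_{\ell_{p,q}(x)}$, $0\le p\le q$, $q\ge1$, descend to $Y$. They have $\nu$-integral zero, and their $C^l$ norms are $O_l(q^l)$.

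If the proposition failed for this $Y$, the Banach--Steinhaus theorem would bound the functionals $(\Sigma_T(1,\cdot)-\nu)/\e(T)$, $T\ge1$, by a multiple of a single $C^l$ norm. This contradicts the choice of $x$.
\end{proof}

\section{Application to Patterson--Sullivan sums}

\begin{proof}[\bf Proof of Corollary \ref{ps}]
Let $f$ be a bounded continuous function on $Y$, and put $\mathcal A(T)=V_T^{-1}\sum_{|g\gamma|<T}f(\gamma y)$. On $[1,\infty)$ this function is bounded, and by Theorem \ref{all} it has Ces\`aro limit $\nu_{y,g}(f)$. Extend it by zero to $(0,1)$. Then the functions $x\mapsto\mathcal A(x/\e)$ tend to the constant $\nu_{y,g}(f)$ in the weak-$*$ topology of $L^\infty(0,\infty)$ as $\e\to0$.

Put $s=\delta+\e$. By Lemma \ref{vol}(1), there is a constant $C>0$, independent of $f$, such that
\begin{align*}
\sum_{\gamma\in\G}e^{-s|g\gamma|}f(\gamma y)&=s\int_1^\infty e^{-sT}V_T\,\mathcal A(T)\,dT+O(1)\\
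&=\frac C{\e^{(r+1)/2}}\Big(\int_0^\infty x^{(r-1)/2}e^{-x}\mathcal A(x/\e)\,dx+o(1)\Big).
\end{align*}
Dividing by the same expression for $f=1$ proves the corollary.
\end{proof}

\end{document}
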